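\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\Qq}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\qu}{/\!/}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Solvability and simplicity]{On solvability, simplicity and fusion rules of a semisimple Hopf algebra}
\author{Claude}
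\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a semisimple Hopf algebra with a solvable representation category can be decomposed by extensions after it has been suitably twisted. The answer is negative in a strong sense: we construct such Hopf algebras, of odd dimension, whose Morita class consists entirely of simple Hopf algebras. In particular, not every semisimple Hopf algebra arises from group algebras through extensions, duals and twists. In dimension $p^aq^b$, we construct Hopf algebras that have the fusion rules of an abelian extension but are not Morita equivalent to any semisolvable Hopf algebra. Thus fusion rules do not determine semisolvability, even up to Morita equivalence.
\end{abstract}

\maketitle

\section{Introduction}

The base field $k$ is algebraically closed of characteristic zero, groups are finite, and Hopf algebras are finite dimensional and semisimple. A solvable group can be broken up along normal subgroups until only groups of prime order remain. This applies to groups of order $p^aq^b$ and to groups of odd order, and the character table of a group tells whether it applies.

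\medbreak
Solvability has been extended to a Hopf algebra $H$ in two ways. Following Montgomery and Witherspoon \cite{MW}, $H$ is \emph{semisolvable} if it has a normal series whose factors are commutative or cocommutative. Following Etingof, Nikshych and Ostrik \cite{ENO2}, one may instead ask that the fusion category $\Rep H$ be \emph{solvable}. The second condition depends only on the Morita class of $\Rep H$, and it holds whenever $\dim H=p^aq^b$ \cite[Theorem 1.6]{ENO2}.

Hopf algebras of prime power dimension are semisolvable \cite{Ma,MW}, and Montgomery asked whether the same holds in dimension $p^aq^b$ \cite{Mo}. Galindo and Natale showed that it does not: a Drinfeld twist of the group algebra of a supersolvable group can be a simple Hopf algebra \cite{GaN}. Their examples separate the two notions of solvability \cite[Remark 4.6]{ENO2}, but the discrepancy disappears when the twist is undone. Likewise, every Hopf algebra of dimension less than $60$ is semisolvable up to a cocycle twist \cite{N-memoir}. It is then natural to ask whether twisting is the only source of discrepancy.

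This is part of a basic question in the classification program surveyed in \cite{A,Mo}: whether all semisimple Hopf algebras can be built from group algebras by extensions, duals and twists. The simple Hopf algebras that we know of in the literature are twists of group algebras, or duals of these \cite{Nk1,GaN}. The non-group-theoretical Hopf algebras of \cite{Nk2} are extensions.

\medbreak
Our main result answers both questions in the negative. Call two Hopf algebras \emph{Morita equivalent} if their representation categories are; this relation includes duality and both kinds of twisting. We prove in Theorem \ref{main} that \emph{there are infinitely many Hopf algebras $H$ of odd, non-prime dimension such that $\Rep H$ is solvable and every Hopf algebra Morita equivalent to $H$ is simple}. Such an $H$ cannot be obtained from group algebras by any sequence of extensions and Morita equivalences; see Corollary \ref{not-generated}.

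\medbreak
The dimensions of these examples have three prime divisors. For two primes, we prove in Theorem \ref{burnside} that \emph{if $p$ and $q$ are odd and $q\equiv-1\pmod p$, there is a Hopf algebra of dimension $p^6q^b$ that is not Morita equivalent to a semisolvable Hopf algebra}. So Montgomery's question has a negative answer even if arbitrary twisting is allowed.

\medbreak
Esca\~nuela Gonz\'alez and Natale \cite{EN} asked whether the solvability of a fusion category is determined by its fusion rules. They obtained positive answers for several Hopf algebras arising from exact factorizations of groups. They also showed that the $S$-matrix of the Drinfeld center detects solvability in the group-theoretical case, a result extended in \cite{N-core}. We settle their question for the Hopf algebraic notion of solvability, in its Morita invariant form: the Hopf algebra of Theorem \ref{burnside} \emph{has the same fusion rules as an abelian extension}. See Theorem \ref{fusion}.

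\medbreak
All our examples are group-theoretical. By Ostrik's classification \cite{O}, the Hopf algebras in their Morita class come from factorizations $G=E_1E_2$ of a fixed group, where a fixed $3$-cocycle is trivial on both factors. We choose the cocycle so that every such factorization is far from exact. The main device is a quadratic form that has no Lagrangian subspace stable under certain prescribed subgroups. Invariant Lagrangian subspaces were used as an obstruction, for a different purpose, in \cite{Nk2,GNN}. Our test for simplicity relies on the fact that a normal Hopf subalgebra yields two commuting objects in the Drinfeld center; compare \cite{Bu,NNW}.

\medbreak
Section \ref{prelim} collects the background. Section \ref{criterion} contains the test for simplicity, and Section \ref{cocycles} the constructions of cocycles. The main theorem is proved in Section \ref{simple}. Section \ref{two-primes} treats dimension $p^aq^b$ and fusion rules.

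\section{Preliminaries}\label{prelim}

We use \cite{EGNO} as a general reference for fusion categories. Two fusion categories are \emph{Grothendieck equivalent} if there is a bijection between their simple objects that preserves the fusion rules \cite{EN}.

\subsection{Semisolvable Hopf algebras}
Let $R$ be a normal Hopf subalgebra of $H$ and put $H\qu R=H/HR^+$. Then $H$ is called an extension of $R$ by $H\qu R$. We have $\dim H=\dim R\,\dim H\qu R$, and $(H\qu R)^*$ is a normal Hopf subalgebra of $H^*$. A Hopf algebra $H\neq k$ is \emph{simple} if its only normal Hopf subalgebras are $k$ and $H$. A simple Hopf algebra that is commutative or cocommutative has the form $k^S$ or $kS$ for a simple group $S$.

The \emph{composition factors} of $H$ are defined recursively. If $H$ is simple, it is its only composition factor. Otherwise one takes the composition factors of $R$ and of $H\qu R$, for some normal $R\neq k,H$. By the Jordan--H\"older theorem of \cite{N-JH}, the result does not depend on the choices. It follows that every composition factor of a semisolvable Hopf algebra, in either the upper or the lower sense of \cite{MW}, is commutative or cocommutative.

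The dual $H^*$, the Drinfeld twists of $H$ and the $2$-cocycle deformations of $H$ are all Morita equivalent to $H$. Depending on conventions, the dual may appear below with the opposite product or coproduct. This affects neither simplicity nor the commutativity or cocommutativity of composition factors, and we do not keep track of it.

\subsection{Group-theoretical Hopf algebras}\label{gt}
Cochains are normalized and written additively, with values in $\Qq/\Zz$, which we identify with the roots of unity in $k$. For a $3$-cocycle $\omega$ on $G$, let $\C(G,\omega)$ be the corresponding pointed fusion category. It is solvable if and only if $G$ is, and solvability is a Morita invariant \cite[Proposition 4.5]{ENO2}.

\begin{definition}
A \emph{transversal pair} for $(G,\omega)$ consists of subgroups $E_1,E_2$ and $2$-cochains $\psi_i$ on $E_i$ such that $d\psi_i=\omega|_{E_i}$, $G=E_1E_2$, and the $2$-cocycle $\psi_1-\psi_2$ on $E_1\cap E_2$ is non-degenerate.
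\end{definition}

Non-degeneracy means that the twisted group algebra is simple. On an abelian group, a $2$-cocycle $\psi$ is non-degenerate exactly when its alternation $\psi(x,y)-\psi(y,x)$ is a non-degenerate pairing.

We recall the following from \cite[Section 3]{O}. The indecomposable module categories over $\C(G,\omega)$ are the categories $\M(E,\psi)$ with $d\psi=\omega|_E$. The category of module functors from $\M(E_1,\psi_1)$ to $\M(E_2,\psi_2)$ has rank one if and only if the pair is transversal. In that case it defines a fiber functor on the category of bimodules over the twisted group algebra $k_{\psi_1}E_1$ in $\C(G,\omega)$. This gives a Hopf algebra $H$ of dimension $|G|$, which we say is \emph{attached} to the pair. Exchanging $E_1$ and $E_2$ replaces $H$ by its dual. Every Hopf algebra whose representation category is Morita equivalent to $\C(G,\omega)$ is attached to some transversal pair. If $E_1\cap E_2=1$, then $H$ is an abelian extension of $k^{E_2}$ by $kE_1$, and hence is semisolvable; see \cite{N-gt}.

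We shall often use the equality $|G|\,|E_1\cap E_2|=|E_1||E_2|$ for a factorization $G=E_1E_2$. Comparing $s$-parts in it shows that, if $X$ is a normal Sylow $s$-subgroup of $G$, then
\begin{equation}\label{sylow}
X=(E_1\cap X)(E_2\cap X).
\end{equation}

\begin{lemma}\label{descent}
Let $H$ be attached to a transversal pair $(E_1,E_2)$ for $(G,\omega)$. Let $G_0$ be a normal subgroup such that $G/G_0$ is abelian and the images of $E_1$ and $E_2$ in $G/G_0$ intersect trivially. Then $(E_1\cap G_0,E_2\cap G_0)$ is a transversal pair for $(G_0,\omega|_{G_0})$. The composition factors of $H$ are those of the Hopf algebra attached to it, together with group algebras of prime order.
\end{lemma}

\begin{proof}
The subgroup $G'=G_0E_1$ is normal in $G$ and contains $E_1$. So the category $\Rep H$ of $k_{\psi_1}E_1$-bimodules is faithfully graded by $G/G'$, and its neutral component is the category of bimodules in $\C(G',\omega)$. Hence $H$ has a central Hopf subalgebra $k^{G/G'}$, and this neutral component is the representation category of the quotient $H'$ \cite[Theorem 3.8]{GN}.

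The forgetful functor of $\Rep H'$ comes from the restriction of $\M(E_2,\psi_2)$ to $\C(G',\omega)$. Since $G'E_2=G$, this restriction is $\M(E_2\cap G',\psi_2)$. By hypothesis $E_2\cap G'=E_2\cap G_0$. Thus $H'$ is attached to $(E_1,E_2\cap G_0)$. Now apply the same argument to the dual of $H'$, using the normal subgroup $G_0$ of $G'$, which contains $E_2\cap G_0$.
\end{proof}

\subsection{Lagrangian algebras}\label{lagr}
An object of the Drinfeld center $\Z(\C(G,\omega))$ is a $G$-graded vector space with a projective action of $G$ that conjugates degrees. The action on the neutral component is linear. The braiding is $x\otimes y\mapsto gy\otimes x$ for $x$ of degree $g$.

Indecomposable module categories over a fusion category correspond to Lagrangian algebras in its center \cite[Proposition 4.8]{DMNO}. The algebra $L(E,\psi)$ corresponding to $\M(E,\psi)$ is induced from the twisted group algebra $k_\psi E$ \cite{DS}. Thus it is a direct product, indexed by the cosets $gE$, of twisted group algebras of the subgroups $gEg^{-1}$. The group $G$ permutes the factors, and the neutral component is the algebra $k^{G/E}$ of functions on $G/E$.

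\begin{lemma}\label{subalg}
Let $A$ be a unital subalgebra of $L(E,\psi)$ in $\Z(\C(G,\omega))$. There are subgroups $N\subseteq E\subseteq D$ of $G$ such that the neutral component of $A$ is $k^{G/D}$, the support of $A$ contains $N$, and $\dim A=[G:D]\,|N|$.
\end{lemma}

\begin{proof}
The neutral component is a $G$-stable subalgebra of $k^{G/E}$, so it equals $k^{G/D}$ for some $D\supseteq E$. Let $\varepsilon$ be the characteristic function of the coset $D$. Then $\dim A=[G:D]\dim\varepsilon A$.

Let $a\in\varepsilon A$ be nonzero and homogeneous, of degree $g$ of order $n$. Then $a^n$, with any bracketing, is nonzero and of neutral degree. So it is a nonzero multiple of $\varepsilon$, and the projection of $a$ to the factor $k_\psi E$ is nonzero. Hence $\varepsilon A$ embeds as a graded subalgebra of $k_\psi E$. Such a subalgebra is spanned by a subgroup $N$ of $E$.
\end{proof}

\subsection{Cochains on semidirect products}\label{average}
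Let $X$ be an $s$-group acted on by a group $\Delta$ of order prime to $s$. A cochain on $X$ with values in the $s$-primary part of $\Qq/\Zz$ can be averaged over $\Delta$. A $\Delta$-invariant cochain $f$ extends to $X\rtimes\Delta$ by the formula
\[
(x_1\delta_1,\dots,x_n\delta_n)\longmapsto f\bigl(x_1,\ \delta_1(x_2),\ \dots,\ \delta_1\cdots\delta_{n-1}(x_n)\bigr).
\]
Both operations commute with $d$ and with restriction to $\Delta$-stable subgroups of $X$. The extension is also compatible with restriction to subgroups of $\Delta$, and it vanishes on $\Delta$.

If $X$ is an elementary abelian $s$-group with $s$ odd, the cup product gives a natural embedding of the space of quadratic forms on $X$ into $H^4(X,\Zz)\cong H^3(X,\Qq/\Zz)$. The class of a form $\nu$ restricts to zero on a subgroup $X'$ if and only if $\nu|_{X'}=0$.

\section{A criterion for simplicity}\label{criterion}

Identify $\Z(\Rep H)$ with the category of left Yetter--Drinfeld modules over $H$. It contains two distinguished Lagrangian algebras. The first is $L_1=H$, with the adjoint action and the regular coaction; it corresponds to the regular module category of $\Rep H$. The second is the analogous algebra $L_2=H^*$, on which $H$ acts by translations and coacts dually to the adjoint action of $H^*$; it corresponds to the forgetful functor. If $H$ is attached to a transversal pair for $(G,\omega)$, then the equivalence $\Z(\Rep H)\cong\Z(\C(G,\omega))$ therefore takes $L_i$ to $L(E_i,\psi_i)$.

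\begin{lemma}\label{commute}
Let $R$ be a normal Hopf subalgebra of $H$. Then $A_1=R\subseteq L_1$ and $A_2=(H\qu R)^*\subseteq L_2$ are subalgebras in $\Z(\Rep H)$, and the double braiding on $A_1\otimes A_2$ is the identity.
\end{lemma}

\begin{proof}
The first claim holds because $A_1$ and $A_2$ are normal Hopf subalgebras of $H$ and $H^*$. The action of $H$ on $A_2$ factors through $H\qu R$, so $R$ acts trivially on $A_2$. Hence, for $x\in R$ and $w\in A_2$,
\[
c(x\otimes w)=x_1w\otimes x_2=w\otimes x.
\]
The Yetter--Drinfeld condition $x_1w_{-1}\otimes x_2w_0=(x_1w)_{-1}x_2\otimes(x_1w)_0$ becomes $xw_{-1}\otimes w_0=w_{-1}x\otimes w_0$. Therefore
\[
c(w\otimes x)=w_{-2}\,x\,S(w_{-1})\otimes w_0=x\otimes w.\qedhere
\]
\end{proof}

In a semidirect product $G=Y\rtimes\Gamma$, a bar will denote images in $\Gamma$.

\begin{proposition}\label{test}
Let $G=Y\rtimes\Gamma$, where $\Gamma\neq1$ and $Y$ is an abelian group of order prime to $|\Gamma|$. Let $H$ be attached to a transversal pair $(E_1,E_2)$ for $(G,\omega)$. Assume that:

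(a) $Y^\Gamma=0$;

(b) $(h-1)(g-1)Y\neq0$ for all $g,h\in\Gamma\setminus\{1\}$;

(c) the images of $\bar E_1$ and $\bar E_2$ in every nontrivial quotient of $\Gamma$ intersect nontrivially.

\noindent Then $H$ is simple.
\end{proposition}

\begin{proof}
Let $R$ be a normal Hopf subalgebra, and regard the algebras $A_1,A_2$ of Lemma \ref{commute} as subalgebras of $L(E_1,\psi_1)$ and $L(E_2,\psi_2)$. Let $N_i\subseteq E_i\subseteq D_i$ be given by Lemma \ref{subalg}. Since $\dim A_1\dim A_2=|G|$ and $G=D_1D_2$, we have
\begin{equation}\label{orders}
|N_1||N_2|=|D_1\cap D_2|.
\end{equation}

Let $S_i$ be the subgroup generated by the support of $A_i$. It is normal in $G$ and contains $N_i$. The double braiding preserves the degrees of both tensor factors, so $S_1$ and $S_2$ commute elementwise. If $x\in A_1$ has degree $g$ and $y\in A_2$ has neutral degree, the double braiding sends $x\otimes y$ to $x\otimes gy$. So $S_1$ acts trivially on $k^{G/D_2}$. Together with the symmetric statement, this gives
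\[
[S_1,S_2]=1,\qquad S_1\subseteq D_2,\qquad S_2\subseteq D_1.
\]

For $g\in\bar S_1$ the subgroup $(g-1)Y$ lies in $S_1$, and so it is fixed by $\bar S_2$. By (b), one of $\bar S_1,\bar S_2$ is trivial. The rest of the argument is symmetric in the two indices, so suppose that $S_1\subseteq Y$.

Take the parts prime to $|Y|$ in \eqref{orders}. Since $\bar N_1=1$, we get
\[
|\bar N_2|=|\bar D_1||\bar D_2|/|\Gamma|=|\bar D_1\cap\bar D_2|.
\]
But $\bar N_2\subseteq\bar S_2\cap\bar D_2\subseteq\bar D_1\cap\bar D_2$. Hence $\bar D_1\cap\bar D_2=\bar N_2\subseteq\bar S_2$. As $\bar S_2\subseteq\bar D_1$, the modular law shows that the images of $\bar D_1$ and $\bar D_2$ in $\Gamma/\bar S_2$ intersect trivially. By (c), $\bar S_2=\Gamma$.

Now $S_2$ contains $[Y,\Gamma]$, which equals $Y$ by (a). So $S_2=G$. It follows that $D_1=G$ and $S_1\subseteq Y^\Gamma=0$. Thus $\dim A_1=1$. In the symmetric case $\dim A_2=1$. Therefore $R=k$ or $R=H$.
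\end{proof}

\section{Two constructions of cocycles}\label{cocycles}

\subsection{Excluding subgroups by a quadratic form}\label{exclusion}
Let $\Gamma$ be a group of odd order and $r$ an odd prime not dividing $|\Gamma|$. Put $\F=\F_{r^2}$.

\begin{definition}
An \emph{exclusion system} in $\Gamma$ is a set $\B$ of nontrivial cyclic subgroups of prime power order, none of which is conjugate to a subgroup of another, together with the following data. If $B\in\B$ is an $s$-group, we require that $s$ divide $r+1$, and we are given characters $\eta_B,\eta'_B:B\to\F^\times$ of order dividing $s$ such that
\[
\eta_B\neq1,\qquad \eta'_B\neq(\eta_B^g)^{\pm1}\quad\text{for all }g\in N_\Gamma(B).
\]
A subgroup of $\Gamma$ \emph{avoids} $\B$ if it contains no conjugate of a member of $\B$.
\end{definition}

Given an exclusion system, let $W$ be the augmentation ideal of $\F\Gamma$ and define the $\F\Gamma$-module
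\begin{equation}\label{Y}
Y=(W\oplus W)\oplus\bigoplus_{B\in\B}\bigl(\Ind_B^\Gamma\eta_B\oplus\Ind_B^\Gamma\eta'_B\bigr).
\end{equation}
The characters $\eta_B,\eta_B'$ take values of norm one. So each induced module has an invariant hermitian form for which its monomial basis is orthonormal. The standard hermitian form of $\F\Gamma$ is non-degenerate on $W$. Let $(\,,)$ be the orthogonal sum of these forms. Then $\nu(y)=(y,y)$ is a non-degenerate $\Gamma$-invariant quadratic form on the $\F_r$-space $Y$. A \emph{Lagrangian} is an $\F_r$-subspace of half the dimension on which $\nu$ vanishes.

We record two properties of $Y$. First, $Y^\Gamma=0$ if all the characters $\eta'_B$ are nontrivial. Second, $Y$ satisfies condition (b) of Proposition \ref{test}. Indeed, for $g,h\neq1$ the coefficient of the identity in $(h-1)(g-1)$ is $1$ or $2$. So this element acts nontrivially on $\F\Gamma$, and hence on $W$.

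\begin{lemma}\label{witt}
(i) Each subgroup $F$ that avoids $\B$ stabilizes two Lagrangians $Y_F^+$ and $Y_F^-$, which can be chosen so that $Y_F^+\cap Y_{F'}^-=0$ for all such subgroups $F,F'$.

(ii) A subgroup that stabilizes a Lagrangian avoids $\B$.
\end{lemma}

\begin{proof}
(i) Fix $B\in\B$, and choose representatives $g$ of the double cosets $FgB$. The subgroup $g^{-1}Fg\cap B$ is proper in $B$, so $\eta_B$ and $\eta'_B$ are both trivial on it. Hence the rule $fg\otimes1\mapsto fg\otimes1$, for $f\in F$, defines an $F$-equivariant isometry
\[
\phi_F:\Ind_B^\Gamma\eta_B\to\Ind_B^\Gamma\eta'_B.
\]
In the bases given by a fixed set of coset representatives, $\phi_F$ is diagonal, and its entries are roots of unity of odd order. On $W$, let $\phi_F$ be the identity.

Choose $\lambda\in\F$ of norm $-1$, and let $Y_F^\pm$ be the sum of the graphs of the maps $\pm\lambda\phi_F$. These are $F$-stable Lagrangians. Two roots of unity of odd order never add up to zero, so $\phi_F+\phi_{F'}$ is invertible. This gives $Y_F^+\cap Y_{F'}^-=0$.

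\medbreak
(ii) It suffices to show that $B=\langle b\rangle\in\B$ stabilizes no Lagrangian. Let $Y'$ be the eigenspace of $b+b^{-1}$ for the eigenvalue $\eta_B(b)+\eta_B(b)^{-1}\in\F_r$. It is the sum of the isotypic components of $\eta_B$ and $\eta_B^{-1}$. The operator $b+b^{-1}$ is semisimple and self-adjoint. So $Y'$ is non-degenerate, and the orthogonal projection onto $Y'$ is a polynomial in $b$ over $\F_r$. A $B$-stable Lagrangian of $Y$ would therefore meet $Y'$ in a Lagrangian of $Y'$.

We claim that $m=\dim_\F Y'$ is odd. The summand $W\oplus W$ contributes an even number. So does the summand of each $B'\neq B$, because its two halves are isomorphic as $B$-modules by the construction in (i). The same construction applies to the part of the summand of $B$ spanned by the cosets $gB$ with $g\notin N_\Gamma(B)$. Each remaining coset contributes two $B$-stable lines, with characters $\eta_B^g$ and $(\eta'_B)^g$. The second character is never $\eta_B^{\pm1}$. The cosets for which the first is $\eta_B^{\pm1}$ form a subgroup of $N_\Gamma(B)/B$, and this subgroup has odd order. The claim follows.

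Since $Y'$ has an orthonormal basis, $\nu|_{Y'}$ is the orthogonal sum of $m$ copies of the norm form of $\F$. For odd $m$, its discriminant shows that it is not hyperbolic. So $Y'$ has no Lagrangian.
\end{proof}

Let $G=Y\rtimes\Gamma$. By Subsection \ref{average}, the class of $\nu$ is represented by a $\Gamma$-invariant $r$-primary $3$-cocycle on $Y$, and this extends to a cocycle $\omega_Y$ on $G$. For a $3$-cocycle $\gamma$ on $\Gamma$, inflated to $G$, put
\[
\omega=\omega_Y+\gamma.
\]

\begin{proposition}\label{lift}
(i) Let $(\Gamma_1,\Gamma_2)$ be a transversal pair for $(\Gamma,\gamma)$ such that both subgroups avoid $\B$. Then
\[
F_1=Y^+_{\Gamma_1}\rtimes\Gamma_1,\qquad F_2=Y^-_{\Gamma_2}\rtimes\Gamma_2
\]
form a transversal pair for $(G,\omega)$, with $F_1\cap F_2=\Gamma_1\cap\Gamma_2$. The cochain on $F_1$ depends only on $\Gamma_1$ and its cochain.

(ii) If $(E_1,E_2)$ is any transversal pair for $(G,\omega)$, then $Y=(E_1\cap Y)\oplus(E_2\cap Y)$, and both $\bar E_1$ and $\bar E_2$ avoid $\B$.
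\end{proposition}

\begin{proof}
(i) The two Lagrangians are complementary. So $F_1\cap F_2=\Gamma_1\cap\Gamma_2$, and $G=F_1F_2$ by a comparison of orders. On each Lagrangian, $\omega_Y$ is the coboundary of an $r$-primary cochain. Average this cochain over $\Gamma_i$ and extend it to $F_i$. The result trivializes $\omega_Y$ on $F_i$ and vanishes on $\Gamma_i$. Adding the inflation of the given cochain on $\Gamma_i$ produces the required pair.

(ii) Since $\omega$ is cohomologically trivial on $E_i$, the form $\nu$ vanishes on $E_i\cap Y$. By \eqref{sylow} these two subspaces span $Y$, so they are complementary Lagrangians. The Lagrangian $E_i\cap Y$ is stable under $\bar E_i$, and Lemma \ref{witt} (ii) applies.
\end{proof}

\subsection{A non-exact factorization of an abelian group}\label{abelian}
Let $p$ be an odd prime. Let $M$ be a free $\Zz/p^2$-module with a symplectic form $\Omega$, and choose coordinates $x_j,x'_j$ in which $\Omega(x,y)=\sum_j(x_jy'_j-x'_jy_j)$. Put
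\[
K=M/pM,\qquad C=M\times K,\qquad C_1=M\times0,\qquad C_2=\{(x,x+pM):x\in M\}.
\]
Then $C=C_1C_2$, and $T=C_1\cap C_2$ equals $pM\times0$.

Let $u_j,u'_j:C\to\Qq/\Zz$ be the coordinates of $M$ divided by $p^2$, and let $v_j,v'_j$ be those of $K$ divided by $p$. On $C_2$ we have $v_j=pu_j$ and $v'_j=pu'_j$. For a character $u$, write $\tilde u$ for its lift to $[0,1)$, so that $d\tilde u$ is an integral $2$-cocycle. Define
\[
\gamma_0=\sum_j\bigl(v_j\cup d\tilde u'_j-d\tilde u_j\cup v'_j\bigr),\qquad
\psi=-p\sum_j\tilde u_j\cup\tilde u'_j\pmod\Zz.
\]

\begin{lemma}\label{gadget}
The $3$-cocycle $\gamma_0$ vanishes on $C_1$ and on $K$, and it equals $d\psi$ on $C_2$. The alternation of $\psi$ on $T$ is the non-degenerate pairing $(px,py)\mapsto-\Omega(x,y)/p$. In particular, $(C_1,0)$ and $(C_2,\psi)$ form a transversal pair for $(C,\gamma_0)$.
\end{lemma}

\begin{proof}
The characters $v_j,v_j'$ vanish on $C_1$, and the characters $u_j,u'_j$ vanish on $K$. The Leibniz rule gives
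\[
d\psi=\sum_j\bigl(p\tilde u_j\cup d\tilde u'_j-d\tilde u_j\cup p\tilde u'_j\bigr),
\]
which is $\gamma_0$ on $C_2$. Finally, $\psi(px,py)=-\sum_jx_jy'_j/p$.
\end{proof}

\section{Solvable Morita classes of simple Hopf algebras}\label{simple}

Throughout this section $p,\ell,r$ are primes such that
\begin{equation}\label{primes}
p\geq5,\qquad \ell\equiv1\pmod{p^2},\qquad \ell>2p^2+1,\qquad r\equiv-1\pmod{p\ell}.
\end{equation}
By Dirichlet's theorem there are infinitely many such triples. One of them is $(5,101,1009)$.

\subsection{The group $\Gamma$}
Let $\Theta=\langle\theta\rangle$ be cyclic of order $\ell$. Let $\theta$ act by multiplication by $t$ on $M_0=(\Zz/p^2)[t]/(1+t+\dots+t^{\ell-1})$. Put $M=M_0\oplus M_0^*$, with its standard $\Theta$-invariant symplectic form, and keep the notation $K,C,C_1,C_2,T$ of Subsection \ref{abelian}. Put also $\widehat M=\Hom(M,\F_\ell^\times)$. As $\ell$ is a unit modulo $p$, the operator $\theta-1$ is invertible on $M$, $\widehat M$ and $K$.

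Let $V$ be the space of functions $\widehat M\to\F_\ell$. The group $M$ acts on $V$ by $(xf)(\chi)=\chi(x)f(\chi)$, and $\widehat M$ acts by translations. These operators generate a Heisenberg $p$-group $P\subseteq GL(V)$. Its commutator subgroup $Z$ is the group of scalars whose order divides $p^2$, and $P/Z=M\times\widehat M$. The weight spaces of $M$ in $V$ are lines, and $\widehat M$ permutes them transitively. So $V$ is an irreducible $P$-module.

The group $\Theta$ acts on $V$ through its action on $\widehat M$. It normalizes $P$, and $P\rtimes\Theta$ acts faithfully on $V$. Letting $K$ act trivially on $V$, define
\[
\Gamma=V\rtimes\bigl((P\times K)\rtimes\Theta\bigr).
\]
This is a solvable group of odd order. We regard $C=M\times K$ as a subgroup of $P\times K$.

The functional $f\mapsto f(1)$ on $V$ is invariant under $C\rtimes\Theta$. Hence
\[
\rho:V\rtimes(C_2\rtimes\Theta)\to\F_\ell,\qquad\rho(f\,c\,\theta^j)=f(1)-j,
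\]
is a homomorphism. Put
\[
\Gamma_1=P\rtimes\Theta,\qquad\Gamma_2=\ker\rho.
\]

\begin{lemma}\label{pair}
There is a $3$-cocycle $\gamma$ on $\Gamma$ for which $(\Gamma_1,\Gamma_2)$, with suitable cochains, is a transversal pair.
\end{lemma}

\begin{proof}
We have $\Gamma_1\cap\Gamma_2=P\cap C_2=T$. Also
\[
|\Gamma_1||\Gamma_2|/|T|=\ell\,|P||V||M|/|pM|=|\Gamma|,
\]
so $\Gamma=\Gamma_1\Gamma_2$.

Average the cochains $\gamma_0$ and $\psi$ of Lemma \ref{gadget} over $\Theta$, and extend them to $C\rtimes\Theta$. The resulting cocycle vanishes on $C_1\rtimes\Theta$, and it is the coboundary of the resulting $2$-cochain on $C_2\rtimes\Theta$. The alternation on $T$ is unchanged, since $\Omega$ is invariant. Now pull back along the projection $\Gamma\to C\rtimes\Theta$ with kernel $VZ\widehat M$. This projection maps $\Gamma_i$ into $C_i\rtimes\Theta$ and is the identity on $T$.
\end{proof}

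\subsection{The exclusion system}
Put $U=M\times\widehat M\times K$, and let $\sigma:\Gamma\to U\rtimes\Theta$ be the projection, whose kernel is $VZ$. The subgroups $U_1=M\times\widehat M$ and $U_2=C_2$ of $U$ are proper and $\Theta$-stable, and $U_1\cap U_2=T$.

Let $B_0\subseteq V$ be generated by the constant function $1$. Let $\B$ consist of $B_0$ and one representative of each conjugacy class of cyclic $p$-subgroups $B$ of $\Gamma$ such that $\sigma(B)$ lies in neither $U_1$ nor $U_2$.

\begin{lemma}\label{system}
The set $\B$ can be made into an exclusion system in which all the characters $\eta'_B$ are nontrivial. The subgroups $\Gamma_1$ and $\Gamma_2$ avoid $\B$.
\end{lemma}

\begin{proof}
Let $B\neq B_0$ belong to $\B$. Since $K$ has exponent $p$, the map $\sigma$ sends every proper subgroup of $B$ into $U_1$. So no member of $\B$ is conjugate to a subgroup of another.

The quotient $B/B^p$ embeds in $K$, on which $\Gamma$ acts through $\Theta$. As $\ell>p$, the normalizer of $B$ acts trivially on $B/B^p$. Take $\eta_B$ of order $p$ and $\eta'_B=\eta_B^2$. Since $p\geq5$, we have $\eta'_B\neq\eta_B^{\pm1}$.

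The group $\Gamma$ acts on $V$ by monomial matrices with entries in $Z$. So the normalizer of $B_0$ acts on $B_0$ by scalars in $Z$. Since $\ell-1>2p^2$, there is $j\in\F_\ell^\times$ outside $\pm Z$. Take any $\eta_{B_0}\neq1$ and $\eta'_{B_0}=\eta_{B_0}^j$.

The $p$-elements of $\Gamma_i$ are mapped into $U_i$ by $\sigma$. The nonzero elements of a conjugate of $B_0$ are functions that vanish nowhere, while $\Gamma_1\cap V=0$ and $\Gamma_2\cap V=\{f:f(1)=0\}$. Hence $\Gamma_1$ and $\Gamma_2$ avoid $\B$.
\end{proof}

\begin{lemma}\label{quotients}
Suppose that $\Gamma=E_1E_2$ and that both subgroups avoid $\B$. Then the images of $E_1$ and $E_2$ in every nontrivial quotient of $\Gamma$ intersect nontrivially.
\end{lemma}

\begin{proof}
Put $W_i=\sigma(E_i)\cap U$. Each element of $W_i$ is the image of a $p$-element of $E_i$, so $W_i\subseteq U_1\cup U_2$. A group is not the union of two proper subgroups, so $W_i$ lies in $U_1$ or in $U_2$. By \eqref{sylow}, $W_1W_2=U$. After renumbering, we may assume that $W_1\subseteq U_1$ and $W_2\subseteq U_2$.

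Then $W_2$ maps onto $K$. The kernel of $U_2\to K$ is the Frattini subgroup of $U_2$, so $W_2=U_2$. By the modular law $U_1=W_1T$. As $T$ lies in the Frattini subgroup of $U_1$, we get $W_1=U_1$.

The Sylow $p$-subgroup of $E_1V/V$ is thus a subgroup of $P$ that maps onto $P/Z$. Since $Z=[P,P]$, it equals $P$. So $E_1\cap V$ is a $P$-submodule of $V$. It does not contain $B_0$, and therefore it is zero. The subspace $E_2\cap V$ does not contain $B_0$ either. Consequently the $\ell$-parts of $|E_1|$ and $|E_2|$ are at most $\ell$ and $|V|$, respectively. Their product is a multiple of $\ell\,|V|$, so both bounds are attained. This forces both $E_1$ and $E_2$ to map onto $\Theta$.

\medbreak
Let $N$ be a proper normal subgroup of $\Gamma$, and let $E_i'$ be the image of $E_i$ in $\Gamma/N$. It suffices to find a prime that divides $|E'_1||E'_2|$ to a higher power than it divides $|\Gamma/N|$.

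Suppose first that $V\subseteq N$. Since $\theta-1$ is invertible on $U$ and $Z=[P,P]$, the conjugates of $\Theta$ generate $\Gamma/V$. So $N/V$ contains no Sylow $\ell$-subgroup of $\Gamma/V$. Hence $N/V\subseteq P\times K$, and the $\ell$-part of $|\Gamma/N|$ is exactly $\ell$. Both $E_1'$ and $E'_2$ map onto $\Theta$, so the prime $\ell$ has the required property.

Suppose now that $V\not\subseteq N$. Then $N\cap V=0$ by irreducibility, so $N$ lies in the centralizer $V\times K$ of $V$. It follows that $N\subseteq K$. The image of $E_1$ in $\Gamma/VK$ contains $P$. The image of $E_2$ in $\Gamma/VZK$ contains the projection of $U_2$, which is $M$. So $|E'_1||E'_2|$ is divisible by $|P||M|$. This exceeds the $p$-part $|P||K|$ of $|\Gamma|$, so the prime $p$ has the required property.
\end{proof}

\begin{theorem}\label{main}
Let $p,\ell,r$ be primes satisfying \eqref{primes}. There is a semisimple Hopf algebra $H$, of dimension $p^a\ell^br^c$ with $a,b,c\geq1$, such that:

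(i) the fusion category $\Rep H$ is solvable and group-theoretical;

(ii) every Hopf algebra Morita equivalent to $H$ is simple.
\end{theorem}

\begin{proof}
Form $G=Y\rtimes\Gamma$ and $\omega=\omega_Y+\gamma$ as in Subsection \ref{exclusion}, using the cocycle of Lemma \ref{pair} and the exclusion system of Lemma \ref{system}. By Proposition \ref{lift} (i), there is a transversal pair for $(G,\omega)$. Let $H$ be attached to it. Then $\dim H=|G|$, and (i) holds because $G$ is solvable.

A Hopf algebra Morita equivalent to $H$ is attached to some transversal pair $(E_1,E_2)$ for $(G,\omega)$. By Proposition \ref{lift} (ii), the factors of $\Gamma=\bar E_1\bar E_2$ avoid $\B$. So Lemma \ref{quotients} gives condition (c) of Proposition \ref{test}. Condition (b) holds for every module of the form \eqref{Y}. Condition (a) holds because all the characters $\eta'_B$ are nontrivial. Hence this Hopf algebra is simple.
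\end{proof}

\begin{corollary}\label{not-generated}
Let $\mathfrak K$ be the smallest class of semisimple Hopf algebras that contains all group algebras and is closed under extensions and Morita equivalence. The Hopf algebras of Theorem \ref{main} do not belong to $\mathfrak K$. In particular, they cannot be obtained from group algebras by extensions, duals, Drinfeld twists and $2$-cocycle deformations.
\end{corollary}

\begin{proof}
Fix $H$ as in the theorem, and let $\mathfrak K'$ be the class of Hopf algebras that are not Morita equivalent to $H$. If a group algebra were Morita equivalent to $H$, the group would be both solvable and simple. It would then have prime order, whereas $\dim H$ is not prime. So $\mathfrak K'$ contains all group algebras.

Suppose that an extension of two members of $\mathfrak K'$ is Morita equivalent to $H$. It is then simple, so it coincides with one of the two members, which is absurd. Thus $\mathfrak K'$ is closed under extensions. It is clearly closed under Morita equivalence. Therefore $\mathfrak K\subseteq\mathfrak K'$.
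\end{proof}

\section{Semisolvability and fusion rules in dimension $p^aq^b$}\label{two-primes}

In this section $p$ and $q$ are odd primes with $q\equiv-1\pmod p$; for example, $p=3$ and $q=5$. Take $M=(\Zz/p^2)^2$ in Subsection \ref{abelian}, and drop the index $j$. Then $|C|=p^6$, and the elements of $C$ of order dividing $p$ form the subgroup $T\times K$.

Let $\epsilon$ be an integer that is not a square modulo $p$, and put
\[
\alpha=v\cup d\tilde v-\epsilon\,v'\cup d\tilde v',\qquad\gamma_1=\gamma_0+\alpha.
\]
The cocycle $\alpha$ is inflated from $C/C_1\cong K$, where it represents an anisotropic quadratic form.

\begin{lemma}\label{alpha}
(i) The subgroups $C_1,K$ form a transversal pair for $(C,\gamma_0)$, and the subgroups $C_1,C_2$ form a transversal pair for $(C,\gamma_1)$. In both cases the cochain on $C_1$ is zero.

(ii) The class of $\gamma_1$ is nonzero on every subgroup of order $p$ of $K$.
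\end{lemma}

\begin{proof}
The first claim in (i) follows from Lemma \ref{gadget}, since $C_1\cap K=1$. Part (ii) follows because $\gamma_0$ vanishes on $K$ and the form represented by $\alpha$ is anisotropic.

On $C_2$ we have $\tilde v=p\tilde u-n$ for an integral $1$-cochain $n$. As $pv=0$, this gives
\[
v\cup d\tilde v=-v\cup dn=d(v\cup n).
\]
The cochain $v\cup n$ vanishes on $T$. The same computation applies to $v'$. So $\alpha|_{C_2}$ is the coboundary of a cochain that vanishes on $T$. Adding this cochain to $\psi$ proves the second claim in (i).
\end{proof}

Let $\B$ be the set of subgroups of order $p$ of $C$ that lie in neither $T$ nor $K$. With any $\eta_B\neq1$ and with $\eta'_B=1$, this is an exclusion system in $\Gamma=C$ for the prime $r=q$. The subgroups $C_1$, $C_2$ and $K$ avoid it. Let $Y$ be the module \eqref{Y}, and put
\[
G=Y\rtimes C,\qquad\omega_0=\omega_Y+\gamma_0,\qquad\omega_1=\omega_Y+\gamma_1.
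\]
Proposition \ref{lift} (i) lifts the two pairs of Lemma \ref{alpha} to $G$. Let $H_0$ be attached to the lift of $(C_1,K)$, which is a pair for $(G,\omega_0)$. Let $H_1$ be attached to the lift of $(C_1,C_2)$, which is a pair for $(G,\omega_1)$. Both Hopf algebras have dimension $p^6q^b$, where $q^b=|Y|$.

\begin{theorem}\label{burnside}
Every Hopf algebra Morita equivalent to $H_1$ has a composition factor that is neither commutative nor cocommutative. In particular, $H_1$ is not Morita equivalent to a semisolvable Hopf algebra.
\end{theorem}

\begin{proof}
Let $H$ be attached to a transversal pair $(E_1,E_2)$ for $(G,\omega_1)$. By Proposition \ref{lift} (ii), the subgroups $\bar E_i$ avoid $\B$. Moreover $\bar E_i\cap K=1$. Otherwise $E_i$ would have a subgroup of order $p$ mapping onto a subgroup of order $p$ of $K$, and the class of $\omega_1$ would be nonzero on it by Lemma \ref{alpha} (ii).

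So all elements of order $p$ in $\bar E_i$ lie in $T$. Hence $\bar E_i$ has rank at most $2$ and order at most $p^4$. Since $C=\bar E_1\bar E_2$ has rank $4$, both subgroups have rank $2$ and contain $T$. Also $|\bar E_1\cap\bar E_2|\leq p^8/p^6$. Therefore
\[
\bar E_1\cap\bar E_2=T.
\]

We now apply Lemma \ref{descent} twice. It applies first to the normal subgroup $G'=Y\rtimes T$, since the images of $E_1$ and $E_2$ in $C/T$ intersect trivially. The groups $E_i'=E_i\cap G'$ map onto $T$.

Next put $Y''=[Y,T]$ and $G''=Y''\rtimes T$, so that $G'/G''\cong Y/Y''$ is an abelian $q$-group. By Proposition \ref{lift} (ii), $Y$ is the direct sum of the $T$-submodules $Y_i=E_i\cap Y$. The image of $E_i'$ in $G'/G''$ is that of $Y_i$, and
\[
Y/Y''=Y_1/[Y_1,T]\oplus Y_2/[Y_2,T].
\]
So Lemma \ref{descent} applies again. Thus the composition factors of $H$ include those of the Hopf algebra $H''$ attached to $(E_1\cap G'',E_2\cap G'')$.

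We apply Proposition \ref{test} to $G''=Y''\rtimes T$. Condition (a) holds by coprimality. Condition (b) is inherited from $Y=Y^T\oplus Y''$. The subgroup $E_i\cap G''$ has $q$-power index in $E'_i$, so it still maps onto $T$, and this gives (c). Therefore $H''$ is simple, and it is a composition factor of $H$.

The dimension of $H''$ is $p^2|Y''|$. By Burnside's theorem there is no simple group of this order. So $H''$ is neither commutative nor cocommutative.
\end{proof}

\begin{theorem}\label{fusion}
The Hopf algebra $H_0$ is an abelian extension, and the fusion categories $\Rep H_0$ and $\Rep H_1$ are Grothendieck equivalent. Hence the fusion rules of a semisimple Hopf algebra do not determine whether it is Morita equivalent to a semisolvable Hopf algebra.
\end{theorem}

\begin{proof}
The two subgroups in the pair defining $H_0$ intersect in $C_1\cap K=1$. So $H_0$ is an abelian extension, and in particular it is semisolvable.

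The pairs defining $H_0$ and $H_1$ have the same first member $(F_1,\psi_1)$, where $F_1=Y^+_{C_1}\rtimes C_1$. Thus $\Rep H_i$ is the category of $k_{\psi_1}F_1$-bimodules in $\C(G,\omega_i)$. The difference $\omega_1-\omega_0=\alpha$ is inflated from a normalized cocycle on $G/YC_1$. So it vanishes whenever one of its arguments lies in $F_1$. Consequently the bimodules, their morphisms and their tensor products over $k_{\psi_1}F_1$ are the same for $i=0$ and $i=1$. Only the associativity constraints differ, so the fusion rules agree. The last assertion follows from Theorem \ref{burnside}.
\end{proof}

\begin{remark}
Both categories in Theorem \ref{fusion} are solvable, so that theorem concerns semisolvability and not the categorical form of the question in \cite{EN}. The Hopf algebras in Theorem \ref{burnside} are not themselves simple. We do not know whether the conclusion of Theorem \ref{main} can hold in a non-prime dimension of the form $p^aq^b$, and we have not tried to minimize the dimensions of our examples.
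\end{remark}

\end{document}
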